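\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title{Faster $\ell_p$-Regression and a Matching Deterministic Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\ell_p$-regression problem asks for the point of least $\ell_p$-norm in an affine subspace of $\R^m$. The best known high-accuracy algorithms use $\Ot(p\,m^{(p-2)/(3p-2)})$ linear system solves (Adil, Kyng, Peng and Sachdeva) or $\Ot(\sqrt m)$ solves (interior point methods). We give a deterministic algorithm that uses $\Ot(p^{1/3}m^{(p-2)/(3p-2)})$ solves. For $\ell_\infty$-regression in $r$ variables, a randomized version uses $\Ot((r/\epsilon)^{1/3})$ solves, improving on $\Ot(r^{1/3}\epsilon^{-2/3})$. We also prove lower bounds for all deterministic algorithms that access the subspace through weighted least squares. Up to logarithmic factors, our bound is optimal in this model for every $2\le p\le\sqrt m$, and $\sqrt m$ is optimal for every larger $p$. In particular, such algorithms need $\Omega(\sqrt m)$ solves for linear programming.
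\end{abstract}

\section{Introduction}

Given a subspace $V\subseteq\R^m$ and a vector $b$, the $\ell_p$-regression problem is
\begin{equation}\label{eq:pure}
\min_{v\in V}\ \|b-v\|_p^p .
\end{equation}
Its two usual forms arise when $V$ is the kernel or the column space of a matrix. For $p=2$ the problem is a linear system, even if the coordinates are weighted, while its $\ell_\infty$ version captures linear programming. Fast algorithms for the values in between solve a sequence of weighted least squares problems, and they are compared by the length of this sequence.

Interior point methods reach high accuracy with $\Ot(\sqrt m)$ solves for every $p$ \cite{NN94}.\footnote{$\Ot$ hides powers of $\log(pm)$, or of $\log(m/\epsilon)$ for $\ell_1$ and $\ell_\infty$. It hides no other dependence on $p$. In informal comparisons we also omit factors of $\log(1/\epsilon)$. We assume $m\ge2$, exact solves and real arithmetic.} Adil, Kyng, Peng and Sachdeva \cite{AKPS24} use $\Ot(p\,m^{(p-2)/(3p-2)})$ solves, which is better for $p$ up to about $m^{1/6}$. We ask what the right number of solves is, as a function of both $m$ and $p$.

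\subsection{Our Contributions}

Our algorithm applies to the general formulation of \cite{AKPS24},
\begin{equation}\label{eq:main}
\min_{Ax=b}\ f(x)=d^\top x+\|Mx\|_2^2+\|Nx\|_p^p ,
\end{equation}
where $M$ and $N$ have at most $m$ rows and the minimum $f^\star=f(x^\star)$ is attained. We factor out $\ker A\cap\ker M\cap\ker N$ and assume it is trivial. A \emph{linear system solve} takes a positive diagonal matrix $R$ and a vector $g$, and minimizes $\Delta^\top(M^\top M+N^\top RN)\Delta-2g^\top\Delta$ over $\Delta\in\ker A$.

\begin{theorem}\label{thm:main}
Let $p\ge2$. Suppose we are given a feasible $x^{(0)}$, a bound $\nu\ge f(x^{(0)})-f^\star$, and $0<\epsilon\le\nu/2$. A deterministic algorithm finds a feasible $x$ with $f(x)\le f^\star+\epsilon$ in
\[
\Ot\Big(p^{1/3}\,m^{\frac{p-2}{3p-2}}\log\frac\nu\epsilon\Big)
\]
linear system solves. If $p\ge C\log m$ for an absolute constant $C$, and $r\ge1$ is an upper bound on $\dim N(\ker A)$, a randomized algorithm does so in $\Ot((pr)^{1/3}\log\frac\nu\epsilon)$ solves. It fails with probability at most $(pm)^{-10}$ per halving of the error.
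\end{theorem}

The new range is $p\ge C\log m$; for smaller $p$ the bound is that of \cite{AKPS24}. In the new range, each solve is accompanied only by $O(1)$ vector operations and products with $M$, $N$ and their transposes.

For Problem \eqref{eq:pure}, a solve is the \emph{query}
\begin{equation}\label{eq:query}
(R,g)\ \longmapsto\ \arg\min_{v\in V}\|v-g\|_R,\qquad\text{where }\|x\|_R^2=x^\top Rx .
\end{equation}

\begin{corollary}\label{cor:pure}
Let $0<\epsilon\le1/2$. For $p\ge2$, Problem \eqref{eq:pure} can be solved deterministically to within a factor $1+\epsilon$ in $\Ot(p^{1/3}m^{(p-2)/(3p-2)}\log\frac1\epsilon)$ queries. The same bound holds for the dual exponent $q=p/(p-1)$. For the $\ell_1$- and $\ell_\infty$-norms, $\Ot((m/\epsilon)^{1/3})$ queries suffice. For $\ell_\infty$, a randomized algorithm succeeds with high probability in $\Ot((r/\epsilon)^{1/3})$ queries, where $r=\dim V$.
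\end{corollary}

Our second result shows that these exponents cannot be lowered by a deterministic algorithm that treats the solver as a black box. The algorithm may use arbitrary weights and unlimited computation between queries.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds for all large $m$. Consider a deterministic algorithm for Problem \eqref{eq:pure}, with $b=\one$ and $\dim V=\lfloor m/2\rfloor$, that accesses $V$ only through the queries \eqref{eq:query}.
\begin{enumerate}
\item For $2\le p<\infty$, reaching a factor $1.1$ of the optimum requires, in the worst case, at least
\[
c\,\min\{p,\sqrt m\}^{1/3}\,m^{\frac{p-2}{3p-2}}\big/\log^{2/3}m\quad\text{queries.}
\]
\item For the $\ell_\infty$-norm and $\epsilon\le1/16$, reaching a factor $1+\epsilon$ requires, in the worst case, at least $c\min\{(m/\epsilon)^{1/3},\sqrt m\}$ queries.
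\end{enumerate}
\end{theorem}

Together with interior point methods, these results determine the deterministic query complexity up to logarithmic factors, for every $p$. The lower bound persists if $V$ is the column space of a matrix and products with that matrix are allowed as queries (Section \ref{sec:ext}). We do not prove a lower bound for randomized algorithms, and whether they can do better remains open. Randomness enters Theorem \ref{thm:main} only to replace $m$ by $r$.

\subsection{Technical Overview}

\paragraph{Rounding a Sublevel Set}
Suppose the Hessian of a convex function is stable on unit balls of some Euclidean norm, and a sublevel set has diameter $D$ in that norm. Then the function can be minimized in $\Ot(D^{2/3})$ solves \cite{CJJ20}. Scale our problem so that the current error is at most $1$. For large $p$, the function $|t|^p$ then acts as a pair of walls near $\pm1$, of thickness $1/p$. Measuring every coordinate in units of $1/p$ gives $D\approx p\sqrt m$. We instead measure each coordinate in units of its distance to the nearer wall at the analytic center of the sublevel set. In these units, a displacement within the set has $\ell_1$-norm $\Ot(m)$ by optimality of the center, and $\ell_\infty$-norm $O(p)$. Hence $D=\Ot(\sqrt{pm})$.

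\paragraph{Finding the Center}
The Hessian of $|t|^p$ is not stable in the longer units. We repair this by lowering the exponent separately on each coordinate that has room to spare. Computing the center needs a good norm as well. We therefore add a large quadratic penalty and halve it repeatedly. Each halving at most doubles the sublevel set, so the previous norm serves to compute the next center.

\paragraph{From $m$ to $r$}
We alternate between computing a weighted center and replacing the weights by leverage scores. After $\log_2m$ rounds we average both the centers and the norms. The iteration does not need to converge.

\paragraph{Lower Bound}
The adversary keeps two positive vectors, $w$ and $z$. Its answers so far are consistent with $w\in V$, which would make the optimum small. They are also consistent with $z\in V^\perp$, which would make it large. To survive a query, the adversary raises $w$ on a few heavily weighted coordinates and $z$ on a few lightly weighted ones. This works whenever the product of the $\ell_2$-norms of the two changes exceeds a constant multiple of $\ip wz$. The lower bound counts how often the two vectors can absorb such changes.

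\subsection{Related Works}

\paragraph{$\ell_p$-Regression}
Bubeck, Cohen, Lee and Li \cite{BCLL18} first improved on $\sqrt m$ for fixed $p$. The exponent $(p-2)/(3p-2)$ is due to \cite{AKPS19}, and the linear dependence on $p$ to \cite{AS20,AKPS24}. Ene, Nguyen and Vladu \cite{ENV25} reach the same exponent by iteratively reweighted least squares. The parameter $m$ can be replaced by the dimension of $V$, with an unoptimized polynomial dependence on $p$ \cite{JLS22,MP26}. For fixed $p$ it can also be replaced by the codimension \cite{JLLS23}, a direction we do not pursue.

\paragraph{$\ell_\infty$-Regression}
Width reduction \cite{CKM11} gave the first bound of the form $m^{1/3}\mathrm{poly}(1/\epsilon)$, for maximum flow. Later work on regression reached $\Ot(m^{1/3}\epsilon^{-2/3})$ \cite{EV19,CJJ20} and $\Ot(r^{1/3}\epsilon^{-2/3})$ \cite{JLS22}. Lee and Sidford \cite{LS19} reach high accuracy in $\Ot(\sqrt r)$ solves.

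\paragraph{Lower Bounds}
Earlier lower bounds concern particular interior point methods or barriers \cite{TY96,BCLL18}, general convex functions with ball or proximal oracles \cite{CJJ20,ABJS24}, or matrix games accessed by matrix-vector products \cite{KS24,WF26}. We know of none that allows arbitrary weighted least squares queries.

\paragraph{Tools We Use}
Lemma \ref{lem:accel} is a version of the ball acceleration theorem of \cite{CJJ20}, which builds on \cite{MS13}. Our proof of it uses the damped momentum step of \cite{CHJ22}. A shrinking quadratic penalty also appears in \cite{CJJ20}. The $\ell_1$ bound at an analytic center is classical, and weighting a barrier by leverage scores comes from \cite{LS19}. The averaging in Lemma \ref{lem:update} extends an argument of Cohen, Cousins, Lee and Yang \cite{CCLY19} to a center that moves with the weights. The lower bound is a resisting oracle argument in the sense of \cite{NY83}, and it uses regularized $\ell_1$ Lewis weights \cite{Lew78,CP15}.

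\subsection{Organization of Paper}
Section \ref{sec:upper} gives the algorithm and proves Theorem \ref{thm:main} and Corollary \ref{cor:pure}. Section \ref{sec:lower}, which can be read independently, proves Theorem \ref{thm:lower}. Appendix \ref{app:accel} proves the acceleration lemma.

\section{Faster Algorithm for Large $p$}\label{sec:upper}

Let $L=C_0\log(pm)$ for a sufficiently large absolute constant $C_0$. Let $k=m$ for the deterministic algorithm and $k=4r$ for the randomized one. Most of this section is devoted to the following result.

\begin{theorem}\label{thm:halve}
Let $p\ge L$. Given a feasible $x_0$ with $f(x_0)\le f^\star+\nu$, Algorithm \ref{alg:halve} returns a feasible $z$ with $f(z)\le f^\star+\nu/2$ in $O((pk)^{1/3}L^6)$ linear system solves. The randomized version fails with probability at most $(pm)^{-10}$.
\end{theorem}

Dividing $d$, $M$ and $N$ by $\nu$, $\nu^{1/2}$ and $\nu^{1/p}$, we may assume $\nu=1$. All points in this section are feasible. The slacks $s_i$, the estimates $\sigma$ and the routine \textsc{Center} are defined below.

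\begin{algorithm}[H]
\caption{Halving the Error}\label{alg:halve}
\begin{algorithmic}[1]
\State $c\gets x_0$, \ $u\gets p^2\one$, \ $\lambda\gets p^2$, \ $J\gets\lceil\log_2m\rceil$
\While{$\lambda>1/(160m)$}
  \State $\lambda\gets\lambda/2$, \ $w^{(1)}\gets\one/m$
  \For{$j=1,\dots,J$}
    \State $z\gets\textsc{Center}(c,u,\lambda,w^{(j)})$, \ $c^{(j)}\gets(z+c)/2$
    \State $u^{(j)}_i\gets w^{(j)}_i/s_i(c^{(j)})^2$ for all $i\in S$, \ $w^{(j+1)}\gets\sigma(u^{(j)})$
  \EndFor
  \State $c\gets\frac1J\sum_jc^{(j)}$, \ $u\gets\frac1J\sum_ju^{(j)}$\label{line:avg}
\EndWhile
\State \Return the last $z$
\end{algorithmic}
\end{algorithm}

\subsection{Preliminaries}

Write $y_i(x)=(Nx)_i$. To \emph{clip} a $C^2$ function to an interval is to replace it, on each side of the interval, by its second order Taylor polynomial at the endpoint. We use acceleration through the following lemma, proved in Appendix \ref{app:accel}.

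\begin{lemma}\label{lem:accel}
Let $F(x)=d^\top x+\|Mx\|_2^2+\sum_i\psi_i(y_i(x))$, where each $\psi_i$ is $C^2$ and $\psi_i''>0$. Let $\|\Delta\|^2=\Delta^\top H\Delta$, where $H=\alpha M^\top M+N^\top RN$, $\alpha>0$, and $R$ is positive diagonal. Suppose we know $\varrho_i>0$, $\Lambda,D\ge2$ and a point $x_1$ such that
\begin{enumerate}
\item $\log\psi_i''$ is $(1/\varrho_i)$-Lipschitz, and $|y_i(\Delta)|\le\varrho_i\|\Delta\|$ for all $\Delta\in\ker A$;
\item $\nabla^2F\preceq\Lambda H$ on $\ker A$;
\item $\{x:F(x)\le F(x_1)\}$ has diameter at most $D$, and $F(x_1)\le\min F+2$.
\end{enumerate}
Then, for $0<\delta\le1/2$, we can find $z$ with $F(z)\le\min\{F(x_1),\min F+\delta\}$ in $O(D^{2/3}\log^3(\Lambda D/\delta))$ solves.
\end{lemma}

Let $\phi(t)=|t|^p$, $y^0=Nx_0$, $\rho=1+8/p$ and $\K=\{x:f(x)\le f(x_0)+1\}$. Note that $\rho\le2$ and $\rho^p\le e^8$. Define the set of \emph{small} coordinates, and an interval for every coordinate, by
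\[
S=\{i:|y_i^0|\le1+5/p\},\qquad
I_i=\begin{cases}[-\rho,\rho]&i\in S,\\ [y_i^0-3/p,\ y_i^0+3/p]&i\notin S.\end{cases}
\]
For $i\in S$ the \emph{slacks} are $s_i^\pm(x)=\rho\mp y_i(x)$ and $s_i=\min\{s_i^+,s_i^-\}$. The function $s_i$ is concave. For $u\in\R^S_{\ge0}$, let
\[
\|\Delta\|_u^2=Q_0(\Delta)+\sum_{i\in S}u_i\,y_i(\Delta)^2,\qquad
Q_0(\Delta)=\|M\Delta\|_2^2+\sum_{i\notin S}\phi''(y_i^0)\,y_i(\Delta)^2 .
\]

\begin{lemma}\label{lem:range}
Let $x,x'\in\K$. Every $y_i(x)$ lies in $I_i$, at distance at least $1/p$ from its endpoints. Moreover, $Q_0(x-x')\le16e^3$.
\end{lemma}
\begin{proof}
We have $f(x)+f(x')-2f(\frac{x+x'}2)\le4$. The left side is $\frac12\|M(x-x')\|_2^2$ plus, for each $i$, the nonnegative term
\[
\int_{a'}^{a}\phi''(t)\min\{t-a',a-t\}\,dt,
\]
where $a'\le a$ are the values $y_i(x)$ and $y_i(x')$. By symmetry assume $a\ge|a'|$. If $a\ge1$ and $a-a'\ge2/p$, the integral over $[a-2/p,a]$ is at least $\frac12(a-2/p)^{p-2}$. So $a\le2/p+8^{1/(p-2)}\le1+5/p$. Thus the two values either differ by less than $2/p$, or are both at most $1+5/p$ in absolute value. Taking $x'=x_0$ gives the first claim.

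For $i\notin S$ we have $|t|\ge1$ on $I_i$, so $\log\phi''$ is $p$-Lipschitz there. The integral is then at least $e^{-3}\phi''(y_i^0)(a-a')^2/4$, which gives the second claim.
\end{proof}

For $u>0$ and $i\in S$, let $\tau_i(u)$ be the maximum of $y_i(\Delta)^2$ over $\Delta\in\ker A$ with $\|\Delta\|_u\le1$. The numbers $u_i\tau_i(u)\le1$ are leverage scores.

\begin{lemma}\label{lem:lev}
For positive $u^{(1)},\dots,u^{(J)}$ we have $\tau_i(\frac1J\sum_ju^{(j)})\le\prod_j\tau_i(u^{(j)})^{1/J}$. Further, given $u>0$, we can compute $\sigma(u)\in[1/m,1]^S$ with $\sigma_i(u)\ge u_i\tau_i(u)$ and $\sum_i\sigma_i(u)\le k$. For $k=m$ this needs no solves. For $k=4r$ it needs $O(L)$ solves and fails with probability at most $(pm)^{-20}$.
\end{lemma}
\begin{proof}
Unless $\tau_i\equiv0$, the function $1/\tau_i(u)=\min\{\|\Delta\|_u^2:A\Delta=0,\ y_i(\Delta)=1\}$ is concave in $u$. The first claim follows by the AM--GM inequality.

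For $k=m$ take $\sigma=\one$. For $k=4r$ we sample as in \cite{SS11}. Let $H$ be the matrix of $\|\cdot\|_u^2$. A solve in $H$ whose right side is Gaussian with covariance $H$ returns $\Delta$ with $y_i(\Delta)\sim\mathcal N(0,\tau_i)$. Averaging $O(L)$ squares gives $\hat\tau_i\in[\tau_i/2,3\tau_i/2]$ for all $i$, with the stated probability. Let $\sigma_i$ be $2u_i\hat\tau_i$ truncated to $[1/m,1]$. The $u_i\tau_i$ are the diagonal entries of a symmetric matrix with rank at most $r$ and eigenvalues in $[0,1]$. Hence $\sum_i\sigma_i\le3r+1$.
\end{proof}

Finally, define the penalized objective and its sublevel set,
\[
f_\lambda(x)=f(x)+\lambda\sum_{i\in S}(y_i(x)-y_i^0)^2,\qquad\K_\lambda=\{x:f_\lambda(x)\le f(x_0)+1\}\subseteq\K .
\]

\begin{definition}[Frame]
A pair $(c,u)$ with $u>0$ is a \emph{frame for $\lambda$ of diameter $D$} if $c\in\K_\lambda$, if $\tau_i(u)\le2s_i(c)^2$ for all $i\in S$, and if $\|x-x'\|_u\le D$ for all $x,x'\in\K_\lambda$.
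\end{definition}

Algorithm \ref{alg:halve} maintains a frame of diameter $D_0=70\sqrt{pkL}$.

\subsection{Computing a Weighted Center}

Fix $\lambda\in[1/(320m),p^2]$, a frame $(c,u)$ for $\lambda$ of diameter $2D_0$, and weights $w\in[0,1]^S$ with $\sum_iw_i\le k$. For $i\in S$ define a reduced exponent and a surrogate for $\phi$,
\[
p_i=\min\{p,\ 20L/s_i(c)\}\ge L,\qquad\phi_i(t)=\rho^p\,(|t|/\rho)^{p_i}.
\]
Let $\beta=1/(20kL)$. Let $\psi_i$ be the following function, clipped to $I_i$:
\[
\phi_i(t)+\lambda(t-y_i^0)^2+\beta w_i\sum_\pm\log\frac{4\rho}{\rho\mp t+s_i^\pm(c)}\quad\text{if }i\in S,
\qquad\qquad\phi(t)\quad\text{if }i\notin S .
\]
Let $F$ be the corresponding function of Lemma \ref{lem:accel}. On the box $\mathcal B=\{x:y_i(x)\in I_i\text{ for all }i\}$, write $F=G+W$, where $W$ collects the logarithmic terms. Each denominator lies in $[1/p,4\rho]$, and $\phi_i\ge\phi$ on $I_i$. Therefore
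\begin{equation}\label{eq:box}
0\le W\le2\beta k\log(8p)\le\tfrac1{10}\quad\text{and}\quad G\ge f_\lambda\qquad\text{on }\mathcal B .
\end{equation}
For $x\in\K_\lambda$ put $\hat x=(19x+c)/20\in\K_\lambda$, so that $s_i(\hat x)\ge s_i(c)/20$. If $p_i<p$, then
$\phi_i(y_i(\hat x))\le e^8e^{-p_is_i(\hat x)/\rho}\le e^{8-L/2}\le1/(10m)$. If $p_i=p$, then $\phi_i=\phi$. Hence
\begin{equation}\label{eq:hat}
G(\hat x)\le f_\lambda(\hat x)+\tfrac1{10}\qquad\text{for all }x\in\K_\lambda .
\end{equation}

\begin{lemma}\label{lem:center}
There is a routine $\textsc{Center}(c,u,\lambda,w)$ that returns $z\in\K_\lambda$ with $F(z)\le\min F+1/(8p)$ in $O((pk)^{1/3}L^4)$ solves.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:accel} with $x_1=\hat x_0$ and the norm $60L\|\cdot\|_u$, and check its three conditions.

\emph{Condition 1.} Let $i\in S$ and $t\in I_i$. If $|t|\ge1/2$, then $|\phi_i'''|\le2p_i\phi_i''$. If $|t|\le1/2$, then $|\phi_i'''|\le e^8p_i^32^{3-p_i}\le2\lambda$, because $p_i\ge L$ and $\lambda\ge1/(320m)$. So $\log(\phi_i''+2\lambda)$ is $2p_i$-Lipschitz. The logarithm of the second derivative of each barrier term is $(2/s_i(c))$-Lipschitz. Sums and clipping preserve such bounds, so we may take $\varrho_i=s_i(c)/(40L)$. The frame gives $|y_i(\Delta)|\le\sqrt2\,s_i(c)\|\Delta\|_u\le\varrho_i\cdot60L\|\Delta\|_u$. For $i\notin S$ take $\varrho_i=1/p$, and use $\phi''(y_i^0)\ge p^2/2$.

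\emph{Condition 2.} For $i\notin S$ we have $\psi_i''\le e^3\phi''(y_i^0)$. For $i\in S$ we have $\psi_i''=O(p^2)$ and $y_i(\Delta)^2\le8\|\Delta\|_u^2$. So $\Lambda=O(mp^2)$ suffices.

\emph{Condition 3.} By \eqref{eq:box} and \eqref{eq:hat}, $F(\hat x_0)\le f(x_0)+\frac1{20}+\frac15$. By \eqref{eq:box}, every point of $\mathcal B$ with $F\le F(\hat x_0)$ lies in $\K_\lambda$, and so by Lemma \ref{lem:range} it is not on the boundary of $\mathcal B$. The set $\{F\le F(\hat x_0)\}$ is convex and contains $\hat x_0\in\mathcal B$. It therefore lies inside $\mathcal B$, and hence inside $\K_\lambda$. In particular $\min F\ge f^\star\ge F(\hat x_0)-2$, and we may take $D=120LD_0$.

Since $D^{2/3}=O((pk)^{1/3}L)$, the lemma follows.
\end{proof}

The next lemma is the source of the improvement. Its conclusion involves $D_0$, although the frame we started from has diameter $2D_0$.

\begin{lemma}\label{lem:diam}
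Let $z$ be the output of \textsc{Center}, let $c'=(z+c)/2$, and let $u'_i=w_i/s_i(c')^2$. Then $\|x-x'\|_{u'}\le D_0$ for all $x,x'\in\K_\lambda$.
\end{lemma}
\begin{proof}
Fix $x\in\K_\lambda$ and let $q_i^\pm=s_i^\pm(\frac{\hat x+c}2)/s_i^\pm(c')$. By Lemma \ref{lem:range}, $s_i^\pm(c')\ge1/p$, so $0\le q_i^\pm\le4p$. Let $t=1/(8p)$. For $q\in[0,4p]$,
\[
\log(1+t(q-1))\ge t(q-1)-t^2(q-1)^2\ge t(q-3)/2 .
\]
Consider $z_t=(1-t)z+t\hat x$. By \eqref{eq:box} and \eqref{eq:hat}, $G(\hat x)-G(z)\le3$. Using the convexity of $G$ and the accuracy of $z$,
\[
-t\le F(z_t)-F(z)\le3t-\beta\sum_{i,\pm}w_i\log(1+t(q_i^\pm-1))\le3t-\frac{\beta t}2\sum_{i,\pm}w_i(q_i^\pm-3).
\]
Thus $\sum_{i,\pm}w_iq_i^\pm\le8/\beta+6k\le166kL$. Since $s_i^\pm(x)\le3s_i^\pm(\frac{\hat x+c}2)$, we get
\[
\sum_{i,\pm}w_i\,\frac{s_i^\pm(x)}{s_i^\pm(c')}\le500kL\qquad\text{for all }x\in\K_\lambda .
\]
For either sign, $|y_i(x-x')|\le s_i^\pm(x)+s_i^\pm(x')$. Choosing the sign that attains $s_i(c')$, and recalling that $I_i$ has length at most $4$,
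\[
\sum_{i\in S}w_i\frac{|y_i(x-x')|}{s_i(c')}\le1000kL,\qquad\max_{i\in S}\frac{|y_i(x-x')|}{s_i(c')}\le4p .
\]
Multiplying these and using Lemma \ref{lem:range} gives $\|x-x'\|_{u'}^2\le4000pkL+16e^3\le D_0^2$.
\end{proof}

\subsection{Updating the Frame}

\begin{lemma}\label{lem:update}
Suppose an iteration of the while loop starts with a frame of diameter $D_0$ for the current $\lambda$. Then Line \ref{line:avg} produces a frame of diameter $D_0$ for $\lambda/2$.
\end{lemma}
\begin{proof}
We have $\K_\lambda\subseteq\K_{\lambda/2}$. If $x\in\K_{\lambda/2}$, then $f_\lambda(\frac{x_0+x}2)\le\frac12f(x_0)+\frac12f_{\lambda/2}(x)$, so $\frac{x_0+x}2\in\K_\lambda$. Thus the old pair is a frame for $\lambda/2$ of diameter $2D_0$, and the calls to \textsc{Center} are valid.

Let $(\bar c,\bar u)$ be the new pair. By convexity $\bar c\in\K_{\lambda/2}$. The form $\|\cdot\|_{\bar u}^2$ is the average of the forms $\|\cdot\|_{u^{(j)}}^2$, so Lemma \ref{lem:diam} bounds the diameter by $D_0$. Finally, Lemma \ref{lem:lev} gives $\tau_i(u^{(j)})\le s_i(c^{(j)})^2\,w_i^{(j+1)}/w_i^{(j)}$. The weights telescope in the product:
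\[
\tau_i(\bar u)\le\Big(\frac{w_i^{(J+1)}}{w_i^{(1)}}\Big)^{1/J}\prod_{j=1}^Js_i(c^{(j)})^{2/J}\le m^{1/J}s_i(\bar c)^2\le2s_i(\bar c)^2 .
\]
The second inequality uses AM--GM and the concavity of $s_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:halve}}

\begin{proof}
The initial pair is a frame for $\lambda=p^2$ of diameter $D_0$. Indeed, $\tau_i(u)\le p^{-2}\le s_i(x_0)^2$. Also, $p^2\sum_{i\in S}(y_i(x)-y_i^0)^2\le2$ on $\K_{p^2}$, so the squared diameter is at most $8+16e^3$. By Lemma \ref{lem:update}, all calls to \textsc{Center} are valid. There are $O(L^2)$ such calls, which gives the number of solves. A union bound over the calls to $\sigma$ gives the failure probability.

In the last iteration $\lambda\le1/(160m)$. So $f_\lambda(x^\star)\le f^\star+16\lambda m\le f^\star+\frac1{10}$, and $x^\star\in\K_\lambda$. Since $f_\lambda(c)\le f^\star+2$, convexity gives $f_\lambda(\hat x^\star)\le f^\star+\frac15$. By \eqref{eq:box} and \eqref{eq:hat},
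\[
f(z)\le F(z)\le F(\hat x^\star)+\tfrac1{8p}\le f^\star+\tfrac15+\tfrac1{10}+\tfrac1{10}+\tfrac1{8p}\le f^\star+\tfrac12 .\qedhere
\]
\end{proof}

\subsection{Complete Algorithm and Pure $\ell_p$ Objectives}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $C$ so that $p\ge C\log m$ implies $p\ge L$. For such $p$, apply Theorem \ref{thm:halve} $\lceil\log_2(\nu/\epsilon)\rceil$ times, and note that $m^{1/3}=O(m^{(p-2)/(3p-2)})$. For $p<C\log m$, use \cite[Theorem 4.1]{AKPS24}. For $2\le p\le\mathrm{poly}(m)$, it gives a deterministic algorithm that solves Problem \eqref{eq:main} to error $\epsilon$ in $O(p\,m^{(p-2)/(3p-2)}\log p\log m\log\frac\nu\epsilon)$ solves.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pure}]
One query decides whether $b\in V$, so assume $b\notin V$. Problem \eqref{eq:pure} is Problem \eqref{eq:main} with $d=0$, $M=0$, $N=I$ and feasible set $b+V$.

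\emph{The case $p\ge2$.} The least squares solution is within a factor $m^{p/2}$ of optimal. This is a good enough start when $p\le2C\log m$. For larger $p$ we use the homotopy of \cite{AKPS24}. If $x$ is within a factor $2$ of optimal for the exponent $p/2$, then
$\|x\|_p^p\le\|x\|_{p/2}^p\le4\|x^\star\|_{p/2}^p\le4m\|x^\star\|_p^p$.
So we start from an exponent between $C\log m$ and $2C\log m$ and double it $O(\log p)$ times, applying Theorem \ref{thm:main} each time.

\emph{The dual exponent.} Consider the $\ell_p$ problem over $\{x\in V^\perp:\ip xb=1\}$. If $v$ answers the query $(R,g)$ for $V$, then $R(g-v)$ answers $(R^{-1},Rg)$ for $V^\perp$. So a query for $U=V^\perp\cap b^\perp$ costs two queries for $V$. Solve this problem to within $1+\delta$ and rescale the solution $x$ so that $\|x\|_p=1$. Let $g=|x|^{p-2}x$ coordinatewise, and let $e$ be the orthogonal projection of $g$ on $U$.

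A step of Euclidean length $\sqrt\delta/p$ along $-e$ changes $\|x\|_p^p$ by at most $-\sqrt\delta\|e\|_2+2\delta$. This change is at least $-\delta$, so $\|e\|_2\le3\sqrt\delta$. Write $g-e=\theta b+v$ with $v\in V$. Then $\|g-e\|_q\le1+3\sqrt{m\delta}$ and $\theta\ip bx=\ip{g-e}x\ge1-3\sqrt{m\delta}$. By H\"older's inequality, $0<\ip bx\le\min_{v'\in V}\|b-v'\|_q$. Hence $(g-e)/\theta\in b+V$ is within $1+\epsilon$ of optimal when $\delta$ is a small multiple of $\epsilon^2/m$.

\emph{The norms $\ell_\infty$ and $\ell_1$.} These are within a factor $m^{1/p}$ of the $\ell_p$- and $\ell_q$-norms respectively. Take $p$ to be a large constant multiple of $\epsilon^{-1}\log m$.
\end{proof}

\section{Lower Bound for Deterministic Algorithms}\label{sec:lower}

A vector $v$ is the answer to the query $(R,g)$ exactly when $v\in V$ and $R(g-v)\in V^\perp$. So all that an algorithm learns is a subspace $X$ of $V$ and a subspace $Y$ of $V^\perp$. The next lemma says that an adversary can keep each of them orthogonal to a well-behaved positive vector. Let $\kappa=10^{-7}$ and $h(t)=t-1-\log t$.

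\begin{lemma}\label{lem:adv}
Let $T,n_1,n_2$ be positive integers, let $a_1,a_2\ge1$, and put $\mu_j=a_jn_j$. Suppose that
\begin{equation}\label{eq:param}
\mu_1,\mu_2\le\kappa m/T\qquad\text{and}\qquad a_1a_2\sqrt{n_1n_2}\ge16m .
\end{equation}
Then any $T$ adaptive queries can be answered so that, at the end, there are orthogonal subspaces $X,Y$ of dimension at most $T$ and vectors $w\perp Y$ and $z\perp X$ such that
\begin{enumerate}
\item the answers are correct for every $V$ with $X\subseteq V\subseteq Y^\perp$;
\item $w\in(\frac12,4a_1)^m$, $z\in(\frac12,4a_2)^m$ and $\sum_iz_i=m$;
\item $\sum_ih(z_i)\le7T\mu_2$.
\end{enumerate}
\end{lemma}

We first deduce the theorem and then prove the lemma.

\subsection{Proof of Theorem \ref{thm:lower}}

\begin{proof}
An algorithm that makes no query must output $0$, and it fails when $\one\in V$. So let $T\ge1$ be an integer no larger than the claimed bound, and run a $T$-query algorithm against Lemma \ref{lem:adv}. Choose $V_0$ and $V_1$ of dimension $\lfloor m/2\rfloor$ with
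\[
X\subseteq V_0\subseteq(Y+\R z)^\perp,\qquad X+\R w\subseteq V_1\subseteq Y^\perp .
\]
The algorithm outputs the same $v$ on both. If it is correct on $V_0$, then $v\perp z$, so
\begin{equation}\label{eq:dual}
\ip z{\one-v}=m .
\end{equation}
On the other hand, $v_1=w/(4a_1)$ lies in $V_1$, and $\|\one-v_1\|_\infty\le1-1/(8a_1)$. We choose the parameters so that $v_1$ is much better than $v$. In both parts $n_1=\lfloor\kappa m/(Ta_1)\rfloor$ and $n_2=1$. We will have $a_1\le\sqrt m$ and $T\le c\sqrt m$. For small $c$ this gives $n_1\ge1$ and $\mu_1\ge\kappa m/(2T)$, and the values of $a_2$ below are at least $1$.

\emph{Part 2.} Take $a_1=\min\{1/(16\epsilon),\sqrt m\}$ and $a_2=\kappa m/T$. Condition \eqref{eq:param} holds when $T$ is at most a small multiple of $(a_1m)^{1/3}$. Since $\|z\|_1=m$, Equation \eqref{eq:dual} gives $\|\one-v\|_\infty\ge1$. But $\|\one-v_1\|_\infty\le1-2\epsilon$, so the algorithm fails on $V_1$.

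\emph{Part 1.} Let $q=p/(p-1)$. Take $a_1=\min\{p,\sqrt m\}$ and $a_2=(\kappa m/(T\log m))^{1/q}$. Condition \eqref{eq:param} holds when $T^{1/q+1/2}$ is at most a small multiple of $a_1^{1/2}m^{1/q-1/2}(\log m)^{-1/q}$. That is, it holds when $T$ is at most a small multiple of
\[
a_1^{\frac p{3p-2}}\,m^{\frac{p-2}{3p-2}}\,(\log m)^{-\frac{2p-2}{3p-2}},
\]
which covers the claimed range. For $0<t\le K$ and $K\ge1$ we have
\[
t^q-1-q(t-1)\le q(q-1)K^{q-1}(1+\log K)\,h(t).
\]
Both sides vanish at $t=1$, so it suffices to compare derivatives. For $t\ge1$, use $t^{q-1}-1\le(q-1)t^{q-1}\log t$ and $\log t\le(1+\log t)(1-1/t)$. For $t\le1$, use $1-t^{q-1}\le(q-1)(1/t-1)$. Summing over $t=z_i$ with $K=4a_2$, and using $q-1=1/(p-1)$,
\[
\|z\|_q^q\le m+\frac{56(1+\log4m)\,Ta_2^q}{p-1}\le m\Big(1+\frac{0.01}{p-1}\Big).
\]
By \eqref{eq:dual} and H\"older's inequality, $\|\one-v\|_p^p\ge m^p/(\|z\|_q^q)^{p-1}\ge e^{-0.01}m$. Since $a_1\le p$, we have $\|\one-v_1\|_p^p\le e^{-1/8}m$. The ratio exceeds $1.1$, so the algorithm fails on $V_1$.
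\end{proof}

\subsection{Two Geometric Lemmas}

The first lemma gives a condition under which a query has an answer that rules out neither vector.

\begin{lemma}\label{lem:answer}
Let $g,\xi,\zeta$ lie in a Euclidean space of dimension at least $3$, with $\ip\xi\zeta\ge0$. Suppose that
\[
\dist(\lambda\xi+\lambda^{-1}\zeta,\ \R g)^2\ge4\ip\xi\zeta\qquad\text{for all }\lambda>0 .
\]
Then $g=v+y$ for some $v,y$ with $v\perp y$, $v\perp\zeta$ and $y\perp\xi$.
\end{lemma}
\begin{proof}
The case $g=0$ is trivial, so let $\|g\|=1$. For all real $s,t$,
\[
\ip g{s\xi+t\zeta}^2=\|s\xi+t\zeta\|^2-\dist(s\xi+t\zeta,\R g)^2\le\|s\xi+t\zeta\|^2-4st\ip\xi\zeta=\|s\xi-t\zeta\|^2 .
\]
The inequality is trivial if $st\le0$, and it is the hypothesis if $st>0$. Hence $s\xi-t\zeta\mapsto\ip g{s\xi+t\zeta}$ is a well-defined linear functional of norm at most $1$. So there is $g'$ with $\|g'\|\le1$, $\ip{g'}\xi=\ip g\xi$ and $\ip{g'}\zeta=-\ip g\zeta$. Adding a vector orthogonal to $\xi$ and $\zeta$, we may assume $\|g'\|=1$. Take $v=(g+g')/2$ and $y=(g-g')/2$.
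\end{proof}

The second lemma restores orthogonality after a few coordinates are raised, using a correction that is small in every coordinate.

\begin{lemma}\label{lem:correct}
Let $\mathcal F\subseteq\R^m$ be a subspace of dimension at most $D$, where $D\ge1$, and let $s\in\R^m_{>0}$. There is $\omega\in\R^m_{>0}$ with $\sum_i\omega_i\le2D$ such that the following holds. For every $\alpha\in\R^m$, with $\eta=\sum_i|\alpha_i|\omega_i/s_i$, there is $\gamma$ satisfying
\[
\alpha+\gamma\perp\mathcal F,\qquad\max_i|\gamma_i|/s_i\le\eta,\qquad\sum_i(\gamma_i/s_i)^2\le\eta^2m/D .
\]
\end{lemma}
\begin{proof}
Take a matrix whose columns form a basis of $\mathcal F$, and let $b_i$ be $s_i$ times its $i$th row. Let $\Sigma=\sum_ib_ib_i^\top/\omega_i$. Choose $\omega$ to minimize $\log\det\Sigma+\sum_i\omega_i$ subject to $\omega_i\ge D/m$. A minimizer exists because the objective tends to infinity with $\max_i\omega_i$. By optimality, $b_i^\top\Sigma^{-1}b_i\le\omega_i^2$, with equality whenever $\omega_i>D/m$. Since $\sum_ib_i^\top\Sigma^{-1}b_i/\omega_i=\dim\mathcal F$, we get $\sum_i\omega_i\le2D$.

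Let $\bar b=\sum_i(\alpha_i/s_i)b_i$, so that $\|\bar b\|_{\Sigma^{-1}}\le\eta$. Put $\gamma_i=-s_i\,b_i^\top\Sigma^{-1}\bar b/\omega_i$. Then $\sum_i(\gamma_i/s_i)b_i=-\bar b$, which says $\alpha+\gamma\perp\mathcal F$. Cauchy--Schwarz gives $|\gamma_i|/s_i\le\eta$. Finally, $\frac Dm\sum_i(\gamma_i/s_i)^2\le\sum_i\omega_i(\gamma_i/s_i)^2=\|\bar b\|_{\Sigma^{-1}}^2\le\eta^2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:adv}}

\begin{proof}
For $j=1,2$ and $x\in(\frac12,4a_j)$, define a barrier and a slack,
\[
\varphi_j(x)=h(2x-1)+h\Big(\frac{4a_j-x}{4a_j-1}\Big),\qquad s_j(x)=\min\{x-\tfrac12,\ 4a_j-x\}.
\]
We use the following elementary facts.
\begin{itemize}
\item $\varphi_j\ge h$ everywhere, and $\varphi_j\ge0.09$ outside $[\frac34,\frac54]$.
\item On $[\frac34,\frac54]$ we have $|\varphi_j'|\le3$ and $\frac14\le s_j\le1$. For all $x\le4a_j-1$ we have $\varphi_j'(x)\le3$.
\item If $|\gamma|\le s_j(x)/2$, then $\varphi_j(x+\gamma)\le\varphi_j(x)+\varphi_j'(x)\gamma+2\gamma^2/s_j(x)^2$.
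\end{itemize}
Start with $X=Y=0$ and $w=z=\one$. After $t$ queries we maintain that $X\perp Y$, $w\perp Y$, $z\perp X$, that $X$ and $Y$ have dimension at most $t$, that items 1 and 2 hold, and that
\[
\ip wz=m,\qquad\sum_i\varphi_1(w_i)\le7t\mu_1,\qquad\sum_i\varphi_2(z_i)\le7t\mu_2 .
\]
The last bound implies item 3. Let $(R,g)$ be the next query, with $t<T$.

\paragraph{Choosing Coordinates.}
Scaling $R$ does not change the answer, so assume its median entry is $1$. Call $i$ \emph{good} if $w_i,z_i\in[\frac34,\frac54]$. At most $14\kappa m/0.09$ coordinates are not good. So there are disjoint sets $G_1,G_2$ of good coordinates, each of size at least $m/3$, with $R_{ii}\ge1$ on $G_1$ and $R_{ii}\le1$ on $G_2$. Let
\[
Z=X+R^{-1}Y+\spn\{g,w,R^{-1}z\},\qquad\dim Z\le5T .
\]
Let $\Pi_1$ be the orthogonal projector in $\R^{G_1}$ onto the restriction of $Z$ to $G_1$. Let $\Pi_2$ be the orthogonal projector in $\R^{G_2}$ onto the restriction of $RZ$ to $G_2$.

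\paragraph{Updating the Vectors.}
We construct $w'=w+\alpha_1+\gamma_1$, and then $z'=z+\alpha_2+\gamma_2$. For each, apply Lemma \ref{lem:correct} with $D=5T$, with slacks $s_1(w_i)$ or $s_2(z_i)$, and with the subspace
\[
\mathcal F_1=Y+\spn\{z,\varphi_1'(w)\}\qquad\text{or}\qquad\mathcal F_2=X+\spn\{w',\one,\varphi_2'(z)\}.
\]
At most $m/10$ coordinates have $\omega_i>100T/m$, and at most $m/20$ have $(\Pi_j)_{ii}>100T/m$. Pick $n_j\le\kappa m$ coordinates of $G_j$ with neither property. Let $\alpha_j$ equal $a_j$ on these and $0$ elsewhere, and let $\gamma_j$ be its correction. Then $\|\alpha_j\|_1=\mu_j\le\|\alpha_j\|_2^2$ and $\eta\le400T\mu_j/m\le400\kappa$. Writing $s$ for the vector of slacks,
\begin{equation}\label{eq:small}
\sum_i\Big(\frac{\gamma_{j,i}}{s_i}\Big)^2\le32000\,\kappa\mu_j\le\frac{\mu_j}{64},
\qquad
\|\Pi_j\alpha_j\|_2\le\mu_j\sqrt{\frac{100T}m}\le\frac{\|\alpha_j\|_2}4 .
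\end{equation}
In particular, $\gamma_j$ restricted to the good coordinates has norm at most $\|\alpha_j\|_2/8$.

By the choice of $\mathcal F_1$ and $\mathcal F_2$, we have $w'\perp Y$, $z'\perp X$, $\ip{w'}{z'}=m$ and $\sum_iz'_i=m$. To bound the barrier, first add $\gamma_j$. Since $\alpha_j+\gamma_j$ is orthogonal to the gradient of the barrier, the first order change is at most $3\mu_j$. By \eqref{eq:small}, the second order change is at most $\mu_j/32$. Next add $\alpha_j$. The chosen coordinates rise to at most $2+a_j\le4a_j-1$, which costs at most $3\mu_j$. So both vectors stay in range, and barrier $j$ grows by at most $7\mu_j$.

\paragraph{A Distance Bound.}
Fix $\lambda>0$, and put $\ell_1=\lambda\|\alpha_1\|_2$ and $\ell_2=\lambda^{-1}\|\alpha_2\|_2$. Since $w$ and $R^{-1}z$ lie in $Z$, every element of $\lambda w'+\lambda^{-1}R^{-1}z'+Z$ has the form
\[
e=\lambda(\alpha_1+\gamma_1)+\lambda^{-1}R^{-1}(\alpha_2+\gamma_2)+e_0,\qquad e_0\in Z .
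\]
On $G_1$ we have $\alpha_2=0$ and $R_{ii}\ge1$. On $G_2$ we have $\alpha_1=0$ and $R_{ii}\le1$. So \eqref{eq:small} gives
\[
\|e\|_R\ge\|e|_{G_1}\|_2\ge\tfrac34\ell_1-\tfrac18\ell_1-\tfrac18\ell_2,
\qquad
\|e\|_R\ge\|(Re)|_{G_2}\|_2\ge\tfrac34\ell_2-\tfrac18\ell_2-\tfrac18\ell_1 .
\]
Averaging, $\|e\|_R\ge\frac14(\ell_1+\ell_2)\ge\frac12\sqrt{\ell_1\ell_2}$. By \eqref{eq:param}, $\ell_1\ell_2\ge16m$. Therefore
\begin{equation}\label{eq:far}
\dist_R(\lambda w'+\lambda^{-1}R^{-1}z',\ Z)^2\ge4m .
\end{equation}

\paragraph{Answering the Query.}
In the inner product $\ip x{x'}_R=x^\top Rx'$, the subspaces $X$ and $R^{-1}Y$ are orthogonal. Let $E$ be the orthogonal complement of their sum in this inner product. Let $\bar g,\xi,\zeta$ be the projections of $g,w',R^{-1}z'$ on $E$. Since $w'\perp Y$ and $z'\perp X$, we have $w'-\xi\in X$ and $R^{-1}z'-\zeta\in R^{-1}Y$. Hence $\ip\xi\zeta_R=\ip{w'}{z'}=m$.

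By \eqref{eq:far}, Lemma \ref{lem:answer} applies in $E$ and gives $\bar g=v+y$. Set $X'=X+\R v$ and $Y'=Y+\R\,Ry$. In the standard inner product, the conclusions of that lemma say that $X'\perp Y'$, $z'\perp X'$ and $w'\perp Y'$. Write $g=g_X+g_Y+\bar g$ with $g_X\in X$ and $g_Y\in R^{-1}Y$. We answer $g_X+v\in X'$. Since $R(g-g_X-v)=Rg_Y+Ry\in Y'$, this answer is correct whenever $X'\subseteq V\subseteq Y'^\perp$. All invariants now hold for $t+1$.
\end{proof}

\subsection{Matrix Access and Dual Exponents}\label{sec:ext}

Suppose $V$ is the column space of a matrix $B$, and an algorithm may ask for $Bx$, $B^\top g$ or $(B^\top RB)^{-1}x$. Theorem \ref{thm:lower} still holds, with a smaller $c$. The adversary builds $B$ with orthonormal columns. It keeps an isometry $B$ from a subspace $U$ of the coefficient space onto $X$, and extends it whenever $X$ grows.
\begin{itemize}
\item To answer $Bx$ with $x\notin U$, add to $X$ a unit vector orthogonal to $X+Y+\R z$, and extend $B$ to $U+\R x$. This preserves the invariants and counts as one step.
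\item To answer $B^\top g$, answer the query $(I,g)$ by some $v\in X$, and return $B^{-1}v$.
\item To answer $(B^\top RB)^{-1}x$, first define $Bx$. Then answer the query $(R,R^{-1}Bx)$ by some $v\in X$, and return $B^{-1}v$.
\end{itemize}
The output of the algorithm is treated as one last product. At the end, $B$ extends to an isometry onto either $V_0$ or $V_1$.

The lower bounds also pass to the dual exponents $1\le q\le2$. The minimum of $\|x\|_q$ over $\{x\in V^\perp:\ip x\one=1\}$ is the reciprocal of $\min_{v\in V}\|\one-v\|_p$. As in Section \ref{sec:complete}, each query for this problem costs two queries for $V$. A first query $(I,\one)$ supplies a feasible point, because its answer is orthogonal to $z$ and so differs from $\one$. The optimal norms for $V_0$ and $V_1$ then differ by a factor greater than $1.1^{1/p}$, or greater than $1+\epsilon$ when $q=1$.

\appendix
\section{Acceleration under Stable Hessians}\label{app:accel}

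\begin{proof}[Proof of Lemma \ref{lem:accel}]
We work in the feasible affine space with the inner product given by $H$. A gradient in this inner product costs one solve. Let $x_F$ minimize $F$.

\paragraph{Proximal Step.}
Let $\mu>0$, and let $\bar x$ satisfy $\|\bar x-x_F\|\le2D$. We show how to find $\mu'\ge\mu$ and $z$ such that
\begin{equation}\label{eq:prox}
\|\nabla F(z)+\mu'(z-\bar x)\|\le\tfrac12\mu'\|z-\bar x\|,\qquad\text{and either }\mu'=\mu\text{ or }\|z-\bar x\|\ge0.4 .
\end{equation}
Clip each $\psi_i$ to the interval of radius $\varrho_i$ around $y_i(\bar x)$, and call the resulting function $\bar F$. It agrees with $F$ on the unit ball around $\bar x$. Its Hessian is everywhere within a factor $e$ of $\nabla^2F(\bar x)$.

For a trial value $\mu'$, let $z^*$ minimize $P=\bar F+\frac{\mu'}2\|\cdot-\bar x\|^2$. The iteration $z\gets z-e^{-1}\nabla^2P(\bar x)^{-1}\nabla P(z)$ costs one solve and contracts by $1-e^{-2}$ in the norm of $\nabla^2P(\bar x)$. Starting from $\bar x$, after $O(\log(2+\Lambda/\mu))$ steps we have
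\[
\|z-z^*\|\le\frac{\mu'}{10(e\Lambda+\mu')}\|\bar x-z^*\| .
\]
Then $\|z-\bar x\|$ is between $0.9$ and $1.1$ times $\|z^*-\bar x\|$, and $\|\nabla P(z)\|\le\frac19\mu'\|z-\bar x\|$.

Try $\mu'=\mu,2\mu,4\mu,\dots$ until $\|z-\bar x\|\le1$. Since $\|z^*-\bar x\|\le2\Lambda D/\mu'$, there are $O(\log(2+\Lambda D/\mu))$ trials. At the end $\nabla\bar F(z)=\nabla F(z)$, which gives the first part of \eqref{eq:prox}. Monotonicity of $\nabla\bar F$ implies that $\mu'\|z^*-\bar x\|$ is nondecreasing in $\mu'$. So if the previous trial failed, then $\|z-\bar x\|\ge0.9/2.2>0.4$.

\paragraph{Halving the Error.}
Suppose $F(x)\le F(x_1)$ and $F(x)-\min F\le\mathcal E$. Set $\mu=\mathcal ED^{-2/3}$, $\Gamma=\Gamma_0=D^2/\mathcal E$ and $v=x$. Repeat the following step until $\Gamma\ge3\Gamma_0$. Let $a>0$ solve $\mu a^2=\Gamma+a$, and put $\bar x=(\Gamma x+av)/(\Gamma+a)$. Obtain $\mu'$ and $z$ from \eqref{eq:prox}. With $\theta=\mu/\mu'$ and $g=\nabla F(z)$, update
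\[
\Gamma^+=\Gamma+\theta a,\qquad v^+=v-\theta ag,\qquad x^+=\frac{(1-\theta)\Gamma x+\theta(\Gamma+a)z}{\Gamma^+}.
\]
If $F(x^+)>F(x)$, keep $x$ instead of $x^+$.

Consider the potential $\Phi=\Gamma(F(x)-\min F)+\frac12\|v-x_F\|^2$, which is initially at most $\frac32D^2$. By convexity,
\[
(\Gamma+a)F(z)\le\Gamma F(x)+a\min F+(\Gamma+a)\ip g{z-\bar x}+a\ip g{v-x_F}.
\]
Also $\theta^2a^2=\theta(\Gamma+a)/\mu'$. Combining these with the square of \eqref{eq:prox},
\[
\Phi^+-\Phi\le\frac{\theta(\Gamma+a)}{2\mu'}\big(2\mu'\ip g{z-\bar x}+\|g\|^2\big)\le-\tfrac38\,\mu(\Gamma+a)\|z-\bar x\|^2 .
\]
So $\|v-x_F\|\le2D$ throughout. As $\|x-x_F\|\le D$, the proximal step is always applicable.

A step with $\mu'>\mu$ lowers $\Phi$ by at least $0.06D^{4/3}$, so there are at most $25D^{2/3}$ of these. A step with $\mu'=\mu$ raises $\Gamma$ by $a\ge\sqrt{\Gamma_0/\mu}=\Gamma_0D^{-2/3}$, so there are at most $2D^{2/3}+1$ of these. On termination, $F(x)-\min F\le\Phi/\Gamma\le\mathcal E/2$.

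Starting from $x_1$ and $\mathcal E=2$, we need $O(\log(1/\delta))$ halvings. Each has $O(D^{2/3})$ steps, and each step costs $O(\log^2(\Lambda D/\delta))$ solves.
\end{proof}

\end{document}
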